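\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\bE}{\mathbf E}\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}\newcommand{\bL}{\mathbf L}
\newcommand{\bA}{\mathbf A}\newcommand{\bP}{\mathbf P}\newcommand{\bY}{\mathbf Y}
\newcommand{\EE}{\mathbb E}\newcommand{\OO}{\mathbb O}\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}\newcommand{\NN}{\mathbb N}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
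\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\BC}{\mathcal{BC}}
\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}\newcommand{\Sg}{\Sigma}
\newcommand{\la}{\lambda}\newcommand{\ga}{\gamma}\newcommand{\one}{\mathbf 1}
\newcommand{\hG}{\widehat G}\newcommand{\hT}{\widehat T}\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\Hck}{\mathcal H\mathrm{ck}}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Nat}{Nat}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Act}{Act}
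\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cInd}{c-Ind}

\title{On close fields and Hecke operators on $\mathrm{Bun}_G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be quasisplit. We show that any finite portion of the category of sheaves on $\Bun_G$, together with finitely many Hecke operators, their Weil group actions, and their creation and annihilation maps, is the same over $\FF_q(\!(t)\!)$ and over all sufficiently ramified $p$-adic fields. The coefficients can be any $\Zl$-algebra. It follows that moduli spaces of local shtukas over close fields have the same integral cohomology. It also follows that Li-Huerta's comparison of $L$-parameters holds with $\Ql$-coefficients on the whole Weil group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

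\section*{Introduction}
\subsection*{Close fields}
Put $E'=\FF_q(\!(t)\!)$, and consider a $p$-adic field $E$ whose residue field is $\FF_q$ and whose absolute ramification index is $e$. We always equip $E$ with a uniformizer $\varpi$, given up to $1+p\cO_E$. This identifies $\cO_E/p$ with $\FF_q[t]/t^e$, and one expects each bounded portion of the arithmetic of $E$ to coincide with that of $E'$ once $e$ is large.

Two instances are classical. For $d\leq e$, Deligne \cite{Del84} identified the Weil groups modulo their $d$-th upper ramification subgroups:
\[W/I^d\cong W'/I'^d.\]
Fix a quasisplit connected reductive group $G'$ over $E'$, split by a finite Galois extension with group $Q$. For large $e$, it therefore determines a quasisplit group $G$ over $E$ with the same $L$-group $\hG\rtimes Q$. Kazhdan \cite{Kaz86} and Ganapathy \cite{Gan22,Gan26} then identified the Hecke algebras of $G(E)$ and $G'(E')$ at a given congruence level, again for large $e$.

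Fix a prime $\ell\neq p$ and a square root of $q$ in $\Zl$. Li-Huerta \cite{LH24} proved that the $L$-parameters of Fargues--Scholze \cite{FS21} respect these identifications when the coefficient field is $\Fl$, and that they do so on wild inertia when it is $\Ql$. See \cite[Conjecture 11.7]{GHS} for the motivating question.

\subsection*{Hecke operators}
These $L$-parameters are extracted from the action of Hecke operators on sheaves on $\Bun_G$. The action contains much that semisimple parameters forget, such as monodromy, torsion, and the way representations of different groups are glued together. We prove that the action itself is the same over close fields.

Let $\La$ be a $\Zl$-algebra. We use the category $D(\Bun_G,\La)$ obtained from Scholze's motivic sheaves \cite{Sch25} by $\ell$-adic realization; see \ref{ss:sheaves}. For torsion $\La$, it is the \'etale category of \cite{FS21}. Each representation $V$ of $\hG\rtimes Q$ gives an endofunctor $T_V$ with an action of $W$, and this construction is monoidal and functorial in $V|_{\hG}$. Each object has a stalk at every point $b$ of the Kottwitz set $B(G)$, which is a complex of smooth representations of $G_b(E)$.

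A \emph{level} $\Sg$ is a finite subset of $B(G')$, with a pro-$p$ compact open subgroup $K'_b\subseteq G'_b(E')$ for each of its elements. We write $\Sg\leq\Sg^+$ if the subset grows and the subgroups shrink. Let $D(\Bun_{G'},\La)_\Sg$ consist of the objects whose stalks vanish outside $\Sg$, and whose stalk at each $b$ in $\Sg$ lies in the subcategory generated by $\cInd_{K'_b}^{G'_b(E')}\La$. That subcategory is the derived category of the Hecke algebra of $K'_b$. Every compact object has some level.

For large $e$, we identify $B(G)$ with $B(G')$ in \S\ref{s:groups}. We also construct subgroups $K_b\subseteq G_b(E)$ and Kazhdan isomorphisms
\begin{equation}\label{eqn:Kaz}
\cH(G'_b(E'),K'_b)_\La\cong\cH(G_b(E),K_b)_\La.\tag{$\star$}
\end{equation}
In particular, $D(\Bun_G,\La)_\Sg$ is defined.

\begin{thmA}
Let $\Sg_0$ be a level, let $\cV$ be a finite set of representations of $\hG\rtimes Q$ on finite free $\Zl$-modules, and let $N\geq1$. There exist levels $\Sg_0\leq\dotsb\leq\Sg_N$, an integer $d$, and a normal subgroup $P'\supseteq I'^d$ of $W'$ that is an open subgroup of wild inertia, such that the following holds for all $E$ with $e>d$ and all $\Zl$-algebras $\La$.
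\begin{enumerate}[i)]
\item There is a $\La$-linear equivalence
\[\Phi:D(\Bun_{G'},\La)_{\Sg_N}\xrightarrow{\sim}D(\Bun_G,\La)_{\Sg_N}\]
that is given on stalks by \eqref{eqn:Kaz}.
\item For $V$ in $\cV$ and $j<N$, the functors $T'_V$ and $T_V$ carry level $\Sg_j$ to level $\Sg_{j+1}$. In level $\Sg_{N-1}$, the group $P'$ and its counterpart $P\subseteq W$ act trivially on them, and there is an isomorphism
\[\theta_V:\Phi\circ T'_V\xrightarrow{\sim}T_V\circ\Phi\]
that commutes with every element of $W'/I'^d\cong W/I^d$.
\item Let $x:V_1\otimes\dotsb\otimes V_m\to U_1\otimes\dotsb\otimes U_n$ be $\hG$-equivariant, where the factors lie in $\cV$ and $0\leq m,n\leq N$. In level $\Sg_0$, we have a commutative square
\[\xymatrix{\Phi T'_{V_1}\dotsm T'_{V_m}\ar[r]^-\theta\ar[d]_-{T'_x}&T_{V_1}\dotsm T_{V_m}\Phi\ar[d]^-{T_x}\\
\Phi T'_{U_1}\dotsm T'_{U_n}\ar[r]^-\theta&T_{U_1}\dotsm T_{U_n}\Phi.}\]
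\end{enumerate}
\end{thmA}

\subsection*{Shtukas and local Langlands}
Extend $\cInd_K^{G(E)}\La$ by zero from the locus of trivial bundles, apply $T_{V_1}\dotsm T_{V_m}$, and take the stalk at $b$. The result is the cohomology $R\Ga_c(\Sht_{G,b,K},V_\bullet)_\La$ of the moduli space of local shtukas with $m$ legs, with coefficients in the Satake sheaf of $V_1\boxtimes\dotsb\boxtimes V_m$ \cite[\S IX.3]{FS21}. Local Shimura varieties are the case of one minuscule leg.

\begin{thmB}
Fix $V_1,\dotsc,V_m$ and a pro-$p$ compact open subgroup $K'\subseteq G'(E')$. There exist a level $\Sg$ and an integer $d$ such that, for $e>d$ and all $\La$, the complexes
\[R\Ga_c(\Sht_{G',b,K'},V_\bullet)_\La\quad\text{and}\quad R\Ga_c(\Sht_{G,b,K},V_\bullet)_\La\]
vanish for $b$ outside $\Sg$. For $b$ in $\Sg$, they come from isomorphic complexes of bimodules over $\cH(G_b(E),K_b)_\La$ and $\cH(G(E),K)_\La$. The isomorphism commutes with every element of $(W/I^d)^m$.
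\end{thmB}

\begin{thmC}
Let $b$ be basic, and let $K'\subseteq G'_b(E')$ be a pro-$p$ compact open subgroup. There exists $d$ such that the following holds for $e>d$. Let $\pi'$ be an irreducible smooth representation of $G'_b(E')$ over $\Fl$ or $\Ql$ with nonzero $K'$-invariants, and let $\pi$ be the corresponding representation of $G_b(E)$.
\begin{enumerate}[i)]
\item The Fargues--Scholze parameters $\rho'$ of $\pi'$ and $\rho$ of $\pi$ are trivial on $I'^d$ and $I^d$, and they correspond under Deligne's isomorphism.
\item Suppose that $G'$ is semisimple, the coefficient field is $\Ql$, and the centralizer $S_\rho$ is finite. For every irreducible representation $\chi$ of $S_\rho$, the sheaves $\Act_\chi(\pi')$ and $\Act_\chi(\pi)$ given by the spectral action have corresponding stalks. Hence so do $T'_V(\pi')$ and $T_V(\pi)$, with their Weil group actions, for \emph{all} $V$.
\end{enumerate}
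\end{thmC}

\begin{rems*}\hfill
\begin{enumerate}[1)]
\item For $b=1$, Theorem C.i) recovers \cite[Theorem A]{LH24} and removes the restriction to wild inertia from \cite[Theorem B]{LH24}. Other $b$ give the extended pure inner forms of $G$. The functors $\Act_\chi$ in part ii) are the ones expected to parametrize the members of a supercuspidal $L$-packet \cite[\S X.2]{FS21}.
\item The integer $d$ in Theorem A is ineffective, and it depends on $\ell$, $\Sg_0$, $\cV$, and $N$. We expect that a single $d$ works for all sheaves of a given depth and all $V$. We do not prove this; Theorem C.ii) is our only result that is uniform in $V$.
\end{enumerate}
\end{rems*}

\subsection*{Idea of proof}
We work over the family of local fields constructed in \cite{LH24}, which is parametrized by $S=\NN\cup\{\infty\}$. (Such families are also used in \cite{BI26}.) Our aim is to show that the categories and functors above are constant near $\infty$. There are three obstacles.

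First, a continuous $\ZZ_\ell$-valued function on $S$ need not be constant near $\infty$, so spreading out $\ell$-adic sheaves only gives congruences. We use Berkovich motives \cite{Sch24} instead. In that theory, the cohomology of $S$ consists of locally constant functions.

Second, we must show that the gluing between Harder--Narasimhan strata is constant. Over one field, Fargues--Scholze control the gluing using smooth charts $\cM_b\to\Bun_G$, whose smoothness rests on their Jacobian criterion. We do not reprove that criterion over $S$. The source and target of the chart are both smooth over $S$, which provides a trace map. This gives a candidate for the adjunction that we need, and the candidate can be tested on fibers. The categories then spread out one stratum at a time, in the spirit of \cite{TV07}.

Third, after spreading out the Satake sheaves from $\infty$, we must recognize their fibers as the Satake sheaves of the nearby fields, compatibly with convolution and Weil descent. We deduce this from a rigidity property of the monoidal category $\Rep\hG$.

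\subsection*{Outline}
We treat the groups $G_b$ and their Hecke algebras in \S\ref{s:groups}, and we collect facts about motivic sheaves in \S\ref{s:sheaves}. In \S\ref{s:strata} we study the strata of $\Bun_G$ over $S$, and in \S\ref{s:gluing} we show that their gluing is constant. Satake sheaves are the subject of \S\ref{s:Satake}. The main theorems are proved in \S\ref{s:final}.

\subsection*{Notation}
All v-stacks are small and live over $*=\Spd k$, where $k=\overline\FF_q$. Let $C$ be a completed algebraic closure of $E'$. The letter $T$ denotes an affinoid perfectoid space, and $X_T$ its Fargues--Fontaine curve. Let $O$ be the ring of integers of a finite extension of $\mathbb Q_\ell(\sqrt q)$ over which $\cV$ is defined.

Categories of sheaves are stable $\infty$-categories, $\Hom$ and $\Nat$ denote complexes, and ``generated'' refers to colimits and shifts. Identities between natural transformations are meant up to homotopy. For v-stacks, ``smooth'' means cohomologically smooth.

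\section{Hecke algebras in families}\label{s:groups}
This section recalls the family of local fields, spreads out the groups $G_b$ over it, and proves that their Hecke algebras are constant. Isomorphisms of Hecke algebras are known for all reductive groups \cite{Gan22}, but we need ones that vary continuously in the family.

\subsection{}\label{ss:setup}
For each $e$, there are finitely many pairs $(E,\varpi)$ up to isomorphism. List all of them as $(E_i,\varpi_i)_{i\in\NN}$, put $(E_\infty,\varpi_\infty)=(E',t)$, and let $S$ be the profinite set $\NN\cup\{\infty\}$. A subscript $i$ denotes the fiber at $i$. We often remove finitely many points of $\NN$ from $S$ without comment. This is harmless, because a statement that holds for large $i$ holds for large $e$.

By \cite[\S2]{LH24}, the $E_i$ are the fibers of a locally profinite ring space $\EE$ over $S$. It has a compact open subring $\OO$ and a section $\varpi$. Let $\bE$ be its ring of sections. Let $\bE_m$ and $\breve\bE$ be the analogues for the unramified extensions of degree $m$ and for the completed maximal unramified extensions, with Frobenius $\varphi$. We use two principles.
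\begin{enumerate}[a)]
\item The local ring of $\Spa\bE$ at $\infty$ is henselian, with residue field $E_\infty$. So $E_\infty$-points of smooth $\bE$-schemes lift near $\infty$, and likewise over $\breve\bE$. Finite separable extensions of $E_\infty$ also lift, and the fibers of the lift are given by Deligne's isomorphism \cite[Proposition 2.8]{LH24}.
\item In a Hausdorff space over $S$, if the fiber at $\infty$ of a compact subset lies in a given open subset, then so do the nearby fibers.
\end{enumerate}

Let $\bG$ be the quasisplit group over $\bE$ with fiber $G'$ \cite[6.2]{LH24}. It splits over a $Q$-Galois extension $\bF$ of $\bE$. Any other quasisplit group spreads out in the same way.

If $\bH\subseteq\GL_n$ is a smooth closed subgroup over $\bE$, the groups $\bH(E_i)$ form a group space $\bH(\EE)$. The congruence subgroups $\bH(\EE)\cap(1+\varpi^jM_n(\OO))$ are compact and open. A compact open subgroup of $\bH(E_\infty)$ is a finite union of cosets of a congruence subgroup. By a) and b), it is therefore the fiber of a compact open subgroup $\KK\subseteq\bH(\EE)$, which is unique near $\infty$. Indices of such subgroups in one another are locally constant. In particular, if $\KK_\infty$ is pro-$p$, then so are the nearby $\KK_i$.

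\subsection{}\label{ss:legs}
Tilting lets us use the same space of legs for all $i$. Let $\bE^{\mathrm{perf}}$ be the completion of $\bE[\varpi^{1/p^\infty}]$. Its ring of integers modulo $\varpi$ is $\mathrm{Cont}(S,\FF_q)[t^{1/p^\infty}]/t$ \cite[proof of Lemma 3.9]{LH24}. Hence it is perfectoid with tilt $\mathrm{Cont}(S,E_\infty^{\mathrm{perf}})$. Writing $\Div^1=\Spd\breve\bE/\varphi^\ZZ$, we obtain a morphism
\[S\times\Div^1_\infty\to\Div^1.\]
On fibers, it identifies $C$ with the tilt of a completed algebraic closure $C_i$ of $E_i$, and it gives a homomorphism $W_\infty\to W_i$.

For $d<e_i$, this homomorphism induces Deligne's isomorphism modulo $I^d$. Indeed, the isomorphism $\cO_{C_i}/p\cong\cO_C/t^{e_i}$ is $W_\infty$-equivariant and extends $\cO_{E_i}/p\cong\FF_q[t]/t^{e_i}$. Deligne matches extensions defined by congruent Eisenstein polynomials \cite[1.3]{Del84}. Under the ramification bound, the roots of either polynomial are in bijection with the discs of its approximate roots in this common ring, so the two Galois sets agree.

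Let $\Ga$ be the quotient of $W_\infty$ by the inertia group of $F_\infty$. It is an extension of $\ZZ$ by a finite group, and $\bY=\Spd\breve\bF$ is a $\Ga$-torsor over $\Div^1$. Finite \'etale covers of $S\times\Spd E_\infty$ are constant near $\infty$, so the morphism above lifts to a $\Ga$-equivariant morphism
\[\bY_0:=S\times\Spd\breve F_\infty\to\bY.\]

\subsection{}\label{ss:BG}
Kottwitz \cite{Kot85,Kot14} classifies $B(\bG_i)$ by Newton points and the invariants $\kappa$ of standard Levi subgroups. The classification involves only the root datum with its Galois action, so we identify all of these sets with one set $B(G)$.
\begin{lem*}
Let $\bH$ be a quasisplit reductive group over $\bE$, and let $g$ be in $\bH(\breve\bE)$. Then $\kappa(g_i)=\kappa(g_\infty)$ for large $i$.
\end{lem*}
\begin{proof}
Tori over $\breve E_\infty$ have no $H^1$. By \ref{ss:setup}.a), we can therefore lift $g$ along any surjection whose kernel is a torus. Lifting to a $z$-extension and passing to its abelianization reduces us to tori. Lifting again reduces us to induced tori. There $\kappa$ is given by valuations, which are locally constant \cite[2.3]{LH24}.
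\end{proof}

Let $b$ be in $B(G)$, with dominant Newton point $\nu$, and let $\bM\subseteq\bG$ be the centralizer of $\nu$. Let $\bL\subseteq\bM$ be a minimal standard Levi subgroup in which $b$ has a representative with Newton point $\nu$. For sufficiently divisible $m$, we can choose this representative in $\bL(E_{\infty,m})$ and satisfying the decency equation
\begin{equation}\label{eqn:decent}
b\varphi(b)\dotsm\varphi^{m-1}(b)=(m\nu)(\varpi).\tag{$\dagger$}
\end{equation}
The right side is central in $\bL$, so the scheme of solutions in $\mathrm{Res}_{\bE_m/\bE}\bL$ is a form of $\bL^{m-1}$. It is thus smooth, and our solution lifts to one in $\bL(\bE_m)$, again written $b$. By the lemma, $b_i$ represents the given class for large $i$. Let $\bG_b$ be the inner twist of $\bM$ by $b$. Its fibers are the groups $G_{b_i}$.

\subsection{}\label{ss:Cartan}
Put $\bH=\bG_b$, and let $\bA\subseteq\bH$ be the maximal split central torus of $\bL$. Let $X^+\subseteq X_*(\bA)$ be a closed Weyl chamber for $\bH$.
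\begin{lem*}
There is a compact subset $\Omega\subseteq\bH(\EE)$ such that $\bH(E_i)=\bigcup_{\la\in X^+}\Omega_i\la(\varpi)\Omega_i$ for all $i$ near $\infty$.
\end{lem*}
\begin{proof}
A noncentral rational cocharacter of the twist of $\bL_i$ by $b_i$ would reduce $b_i$ to a smaller standard Levi subgroup. Whether such a reduction exists depends only on $\kappa(b_i)$. By minimality, $\bA_i$ is therefore a maximal split torus of $\bH_i$.

Consider the extended building of $\bM$ over $E_{i,m}$, inside that of the split group over $F_iE_{i,m}$. Metrize all of these using one invariant inner product on cocharacters, giving $\varpi$ valuation $1$. Let $o_i$ be the point defined by the pinning. By the Cartan decomposition for split groups, a subset of $\bH(\EE)$ is relatively compact if its elements move the $o_i$ by a bounded distance.

The orbit of $o_i$ under the twisted action of $\mathrm{Gal}(E_{i,m}/E_i)$ lies in the building of $\bL$. Its diameter is bounded independently of $i$, because $b$ is a section. Its circumcenter $x_i$ is therefore a point of the apartment of $\bA_i$ in the building of $\bH_i$, at bounded distance from $o_i$.

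Let $g$ be in $\bH(E_i)$. Some $h$ in $\bH(E_i)$ fixing $x_i$ moves $gx_i$ into this apartment. The $\la(\varpi)$ act on the apartment by a lattice of translations that does not depend on $i$. So for a suitable $\la$, the element $\la(\varpi)^{-1}hg$ moves $x_i$ by a bounded distance. To move $\la$ into $X^+$, conjugate by representatives of the relative Weyl group, lifted from $\infty$ to the smooth normalizer of $\bA$.
\end{proof}

\subsection{}\label{ss:Kazhdan}
Let $\KK\subseteq\bH(\EE)$ be a compact open subgroup with pro-$p$ fibers. The compactly supported, locally constant, $\KK$-biinvariant functions with values in $\ZZ[\frac1p]$ form a sheaf of algebras $\cH(\KK)$ on $S$. Its stalks are the Hecke algebras of the $\KK_i$. Let $e_\KK$ be its unit. The use of finite presentation in the next proof is due to Kazhdan.
\begin{prop*}
Near $\infty$, there is a unique isomorphism of sheaves of algebras from the constant sheaf with value $\cH(\KK)_\infty$ to $\cH(\KK)$ that is the identity at $\infty$.
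\end{prop*}
We define \eqref{eqn:Kaz} to be its stalk. By uniqueness, it agrees for large $i$ with the isomorphism of \cite[Theorem 6.8]{LH24} when the latter is defined.
\begin{proof}
Lemma \ref{ss:Cartan} gives a finite subset $\Delta\subseteq\bH(\bE)$ such that the sections $g=\delta\la(\varpi)\delta'$, for $\delta,\delta'$ in $\Delta$ and $\la$ in $X^+$, meet every double coset in every fiber.

Choose an embedding $\bH\subseteq\GL_n$ in which $\bA$ is diagonal. Let $\KK'$ be a congruence subgroup contained in $\KK$ and in all $\delta^{\pm1}\KK\delta^{\mp1}$. Its fibers inherit an Iwahori factorization from $\GL_n$ \cite[Proposition 2.1.8]{CGP}, and $\la(\varpi)$ contracts one unipotent factor and expands the other. Hence $\la\mapsto e_{\KK'}\la(\varpi)e_{\KK'}$ is multiplicative on $X^+$. Moreover,
\[e_\KK ge_\KK=(e_\KK\delta)(e_{\KK'}\la(\varpi)e_{\KK'})(\delta'e_\KK).\]

Extend scalars to $\mathbb C$. The algebra $\cH(\KK')_\infty$ is finitely presented \cite[2.13, 3.4]{Ber84}. Lifting generators and relations gives a morphism $\eta$ from the constant sheaf to $\cH(\KK')$ that is the identity at $\infty$. Any given section $f$ satisfies $\eta(f_\infty)=f$ near $\infty$. Since $X^+$ is finitely generated, the displayed formula shows that this holds on a single neighborhood for all the sections $e_\KK ge_\KK$. So $\eta$ restricts to surjections $\eta_i:\cH(\KK)_\infty\to\cH(\KK)_i$.

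Let $\tau$ be the coefficient of the unit. Then $\tau(e_\KK g_ie_\KK)$ is $1$ if $g_i$ lies in $\KK_i$, and $0$ otherwise. By compactness, the first case occurs for only finitely many $\la$. Therefore $\tau\circ\eta_i=\tau$ for large $i$. The form $\tau(ff')$ is nondegenerate, so $\eta_i$ is injective. It matches the elements $e_\KK ge_\KK$, which span the $\ZZ[\frac1p]$-forms. Uniqueness follows from finite generation over $\mathbb C$.
\end{proof}

\section{Motivic sheaves over profinite sets}\label{s:sheaves}
This section states the properties of our sheaf theory and derives consequences for classifying stacks, spatial diamonds, and local fields.

\subsection{}\label{ss:sheaves}
For a v-stack $Y$, let $D_{\mathrm{mot}}(Y)$ be the category of overconvergent motivic sheaves of \cite[\S2]{Sch25}. As in \cite{LH26}, we base change along $\ell$-adic realization:
\[D(Y)=D_{\mathrm{mot}}(Y)\otimes_{D_{\mathrm{mot}}(*)}D(O),\qquad D(Y,\La)=D(Y)\otimes_O\La.\]
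Let $R$ be the ring of locally constant functions $S\to O$. Since $D_{\mathrm{mot}}(*)$ is rigid, the following facts are inherited from \cite{Sch24} and \cite[\S2]{Sch25}.
\begin{enumerate}[a)]
\item $D$ is a six-functor formalism with v-descent and excision, and geometric points detect isomorphisms. Partially proper maps that are representable in locally spatial diamonds and of finite $\mathrm{dim.trg}$ are $!$-able. Open discs are smooth, and pullback to a product with a disc is fully faithful.
\item We have $D(*)=D(O)$ and $D(S)=D(R)$. Proper pushforward of finite cohomological dimension commutes with colimits and base change, and it satisfies the projection formula. The pushforward of $\one$ along a limit of finite \'etale maps is the colimit of the finite pushforwards.
\item Modulo $\ell^n$, the category $D(Y)$ embeds fully faithfully into \'etale sheaves, compatibly with pullback, tensor products, and $!$-pushforward. For $\Bun_G$ over a field, this is an equivalence. We call the limit over $n$ the \emph{realization}.
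\item $D(\Spd C)$ is generated by $\one$, and $R\Ga(\Spd C,\one)=O\oplus O[\frac1\ell](-1)[-1]$. The class of any pseudouniformizer generates the second summand \cite[\S11]{Sch24}.
\end{enumerate}
Realization on compact objects extends to a colimit-preserving functor $r:D(\Spd C)\to D(O)$, which is invariant under automorphisms of $C$ over $k$. We also use that smoothness and universal local acyclicity can be checked on smooth covers of the source and v-covers of the target \cite[\S\S4.5, 4.7]{HM24}.

\subsection{}\label{ss:germs}
The fiber of $R$ at $i$ is a filtered colimit of direct factors of $R$. So if $Z$ is a compact object of an $R$-linear category, then $\Hom(Z,Z')_i=\Hom(Z_i,Z'_i)$. Consequently, morphisms between compact objects and identities between such morphisms spread out from $\infty$. A compact object that vanishes at $\infty$ vanishes nearby. In a constant category $\cE\otimes_OR$, each compact object $Z$ is canonically isomorphic to $Z_\infty\otimes R$ near $\infty$.

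\subsection{}\label{ss:BK}
Let $\bH$ be a smooth linear group over $\bE$, and let $\KK$ run over its compact open subgroups with pro-$p$ fibers. Write $B\bH=S/\underline{\bH(\EE)}$ and $B\KK=S/\underline\KK$. Let $\cInd_\KK\one$ be the $!$-pushforward of $\one$ along the \'etale cover $B\KK\to B\bH$. The following is the relative form of a standard argument \cite[\S5.3]{HM24}.
\begin{lem*}
The morphism $B\bH\to S$ is smooth. For every $Y$ over $S$, the category $D(B\bH\times_SY)$ is generated by the objects $\cInd_\KK\one\boxtimes M$. The $D(Y)$-valued functor $Z\mapsto Z^\KK$ corepresented by $\cInd_\KK\one$ is $D(Y)$-linear, and it commutes with colimits and base change. The endomorphism algebra of $\cInd_\KK\one$ on $B\bH$ is $\cH(\KK)(S)^{\mathrm{op}}\otimes O$.
\end{lem*}
\begin{proof}
Consider $x:S\to B\KK$ and $g:B\KK\to S$, and their base changes to $Y$. The map $x$ is proper, and $x_*\one$ is the union of the permutation sheaves $O[\KK/\KK']$. Hence $x^*Z=\varinjlim Z^{\KK'}$, which gives generation.

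Averaging splits $\one$ off from $x_*\one$. So $x$ is descendable, $g$ is $!$-able with $g_!=g_*$ \cite[\S4.7]{HM24}, and $g_*$ is the retract of $x^*$ given by averaging. This proves the statements about $Z^\KK$ and about endomorphisms.

The complement of $\one$ in each permutation sheaf is self-dual and killed by $g_*$. Thus $D(B\KK\times_SY)$ is the product of $g^*D(Y)$ and the kernel of $g_*$. It follows that $g^!=g^*$ after every base change. So $g$ is smooth, and hence so is $B\bH\to S$.
\end{proof}

\subsection{}\label{ss:ends}
We need a version of \cite[Theorem IV.5.3]{FS21} that is stable under colimits.
\begin{lem*}
Let $\cX$ be a spatial diamond that is partially proper and of finite $\mathrm{dim.trg}$ over $*$.
\begin{enumerate}[i)]
\item The functor $R\Ga(\cX,-)$ commutes with colimits.
\item There is a continuous function $\rad:|\cX\times T|\to\mathbb R_{>0}$ such that preimages of compact intervals $J$ are proper over $T$. If $Z$ lies in the subcategory generated by exterior products, then its pushforward from $\rad^{-1}(J)$ to $T$ is independent of $J$.
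\end{enumerate}
If $\cX$ is defined over $\FF_{q^m}$, we can arrange that its Frobenius multiplies $\rad$ by $q^{\pm m}$.
\end{lem*}
\begin{proof}
We use the version of the theory whose test objects are Banach rings rather than Tate rings. Passing to it does not change the category of sheaves on $*$, or on $T$ once a norm is fixed; see \cite[\S12]{Sch24} and \cite[\S2]{Sch25}.

The absolute values on the residue fields of $\cX$ form a principal $\mathbb R_{>0}$-bundle over the compact Hausdorff quotient of $|\cX|$. Choose a section, on the model over $\FF_{q^m}$ if one is given. Let $\rad$ be the exponent by which the absolute value coming from $T$ differs from this section.

The absolute values with exponent in $J$ define a quasicompact quasiseparated arc-stack $\cX_J$ over the trivially normed field $k$. Its base change to $T$ is $\rad^{-1}(J)$, and it is proper of finite cohomological dimension over $k$. The fibers of $\cX_J\to\cX$ are intervals, so $R\Ga(\cX_J,A)=R\Ga(\cX,A)$ for $A$ in $D(\cX)$. This proves i).

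By \ref{ss:sheaves}.b), the pushforward of $A\boxtimes M$ from $\rad^{-1}(J)$ is $R\Ga(\cX,A)\otimes M$, compatibly with restriction in $J$. These pushforwards commute with colimits, which proves ii).
\end{proof}

\subsection{}\label{ss:fields}
Call a sheaf \emph{unipotent} if it lies in the thick subcategory generated by $\one$.
\begin{lem*}
Let $L$ be a finite separable extension of some $\breve E_i$.
\begin{enumerate}[i)]
\item A uniformizer gives an isomorphism $O\oplus O(-1)[-1]\cong R\Ga(\Spd L,\one)$.
\item Wild inertia of $L$ acts trivially on the restriction of $r$ to the subcategory of $D(\Spd L)$ generated by $\one$.
\item If $i=\infty$, then $D(\Spd L)$ is compactly generated. The $\Hom$ between compact objects is bounded, and every compact object becomes unipotent over a finite extension.
\end{enumerate}
\end{lem*}
\begin{proof}
Modulo $\ell$, part i) is a computation of Galois cohomology. After inverting $\ell$, it follows from \ref{ss:sheaves}.d), because traces make $R\Ga(\Spd L,\one)$ a retract of $R\Ga(\Spd C,\one)$.

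On unipotent objects, $r$ is already computed by $\ell$-adic cohomology over the maximal tamely ramified extension of $L$. This gives ii).

For iii), consider the pushforwards of $\one$ from finite separable extensions, which are compact. If $Z$ is right orthogonal to all of them, then $R\Ga(\Spd C,Z)=0$ by passing to the limit, so $Z=0$. Hence they generate, and the rest follows from i).
\end{proof}

\section{Harder--Narasimhan strata in families}\label{s:strata}
This section extends the description of the strata of $\Bun_G$, and of the charts around them, from one field to the family. The arguments follow \cite{FS21}, with the results of \cite[\S\S4--6]{LH24} as input.

\subsection{}\label{ss:BC}
Let $\cN$ be the vector bundle attached to an isocrystal over $\bE_m$ on which $\varphi^m$ is a power of $\varpi$. Let $\la$ be its slope.
\begin{lem*}
If $\la>0$, then $H^1(X_T,\cN)=0$, and $\BC(\cN)\to S$ is smooth with trivial homology. If $\la<0$, then $H^0(X_T,\cN)=0$, and $\BC(\cN[1])\to S$ is representable in locally spatial diamonds, partially proper, of finite $\mathrm{dim.trg}$, and smooth.
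\end{lem*}
\begin{proof}
By Galois descent, the morphisms between two such isocrystals of the same slope form a finite projective $\bE$-module. So an isomorphism at $\infty$ spreads out, and we can assume that $\cN=\cO(\la)$. After an unramified extension, $\la$ is an integer. The vanishing statements are \cite[Propositions 5.2 and 5.3]{LH24}, and $\BC(\cO(1))$ is a perfectoid open disc \cite[Corollary 4.7]{LH24}.

Over $T$, we have exact sequences $0\to\cO(c)\to\cO(c+1)\to\cO_{T^\sharp}\to0$ \cite[Proposition 4.11]{LH24}. For $c>0$, they make $\BC(\cO(c+1))$ a $\BC(\cO(c))$-torsor over $\mathbb A^1_{T^\sharp}$. For $c<-1$, they make $\BC(\cO(c)[1])$ an $\mathbb A^1_{T^\sharp}$-torsor over $\BC(\cO(c+1)[1])$.

For $c=-1$, they give $\BC(\cO(-1)[1])=\mathbb A^1_{T^\sharp}/\underline\EE$. This is an increasing union of quotients of discs by free actions of the profinite groups $\varpi^{-n}\OO$. It is therefore a partially proper locally spatial diamond, as in \cite[Proposition II.2.5]{FS21}. It is smooth over the classifying stack of $\EE$, and hence smooth by Lemma \ref{ss:BK}.
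\end{proof}

\subsection{}\label{ss:strata}
Let $\Bun\to S$ be the stack of $\bG$-bundles \cite[6.11]{LH24}. Bounding the slopes in a faithful representation defines an open substack $U\subseteq\Bun$ \cite[Proposition 5.7]{LH24}. These substacks exhaust $\Bun$, and each involves only finitely many $b$. Fix one, and shrink $S$ so that \S\ref{s:groups} and \ref{ss:BC} apply to these $b$.

Let $\Bun^b$ be the locus where the bundle has class $b$. The representative from \ref{ss:BG} defines an $\bM$-bundle $\cE_b$, and hence a morphism $s_b:B\bG_b\to U$ that factors through $\Bun^b$. Let $\bP^\pm$ be the opposite parabolic subgroups with Levi $\bM$ defined by $\nu$. After twisting by $\cE_b$, their unipotent radicals are filtered by bundles as in \ref{ss:BC}. We choose signs so that the slopes are positive for $\bP^+$.
\begin{prop*}
The substack $\Bun^b$ is open and closed in the locally closed locus with Newton point $\nu$. For every $Y$ over $S$, pullback is an equivalence $D(\Bun^b\times_SY)\cong D(B\bG_b\times_SY)$.
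\end{prop*}
\begin{proof}
The locus with Newton point $\nu$ is locally closed by \cite[Proposition 6.12]{LH24}. Let $\cE$ be a $T$-point of it, and embed $\bG$ in $\GL_n$. The Harder--Narasimhan filtration of the associated vector bundle \cite[Proposition 5.7]{LH24} is a section of a flag bundle, in which $\cE/\bP^+$ is Zariski closed. The section lies in $\cE/\bP^+$ at every point. Since $X_T$ is sousperfectoid, it defines a reduction of $\cE$ to $\bP^+$.

Let $\cE_\bM$ be the induced $\bM$-bundle. The $\bG_b$-torsor $\mathrm{Isom}(\cE_b,\cE_\bM)$ is trivial at exactly the geometric points where $\cE$ has class $b$. These points form an open subset, on which the torsor is v-locally trivial with automorphism group $\bG_b(\EE)$.

This last assertion is \cite[Proposition 6.13]{LH24}, which does not require a quasisplit group. Indeed, embed $\bG_b$ in some $\GL_n$. Near a point of triviality, the associated vector bundle has slope zero, so it is pro-\'etale locally trivial \cite[Corollary 5.8]{LH24}. The quotient $\GL_n/\bG_b$ is affine, so the torsor becomes a continuous map $|T|\to(\GL_n/\bG_b)(\EE)$. By Hensel's lemma, this map lifts to $\GL_n(\EE)$ near the given point.

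Only finitely many $b$ have Newton point $\nu$, so the first statement follows. By Lemma \ref{ss:BC}, the $\bP^+$-bundle is induced from $\cE_\bM$ once the latter is isomorphic to $\cE_b$. Hence $\Bun^b$ classifies a semidirect product of $\bG_b(\EE)$ with an iterated extension of positive Banach--Colmez spaces. These are smooth with trivial homology, so the second statement follows as in \cite[Proposition V.2.2]{FS21}.
\end{proof}

\subsection{}\label{ss:charts}
Let $\cM_b$ be the stack of $\bP^-$-bundles whose $\bM$-bundle is isomorphic to $\cE_b$ at all geometric points. We have morphisms
\[B\bG_b\xleftarrow{\gr}\cM_b\xrightarrow{f}U.\]
The split bundles give a section of $\gr$, whose composition with $f$ is $s_b$. The fibers of $f$ over $S$ are the charts of \cite[\S V.3]{FS21}. In particular, $f$ sends nonsplit bundles to strata with strictly smaller Newton point, and each $f_i$ is smooth \cite[Theorem 3.1]{Sch25}.

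Let $\tM_b=\cM_b\times_{B\bG_b}S$, and let $\cX_b\subseteq\tM_b$ be the complement of the zero section.
\begin{prop*}\hfill
\begin{enumerate}[i)]
\item The stacks $\cM_b$ and $U$ are smooth over $S$.
\item A power $\ga$ of Frobenius contracts $\tM_b\times_ST$ to the zero section: there is a quasicompact open $\cW\supseteq\ga\cW$ whose translates exhaust the space and form a neighborhood basis of the zero section.
\item The v-sheaf $\cX_b$ satisfies the hypotheses of Lemma \ref{ss:ends}.
\end{enumerate}
\end{prop*}
\begin{proof}
Filtering the unipotent radical makes $\tM_b$ an iterated torsor under spaces $\BC(\cN[1])$ of negative slope. The torsors are trivial over affinoid perfectoid spaces, because $X_T$ has no $H^2$. So $\tM_b\to S$ has all the properties listed in Lemma \ref{ss:BC}. By Lemma \ref{ss:BK}, $\cM_b$ is smooth over $S$.

For $U$, consider the stack of modifications of exact type $\mu$ from a geometrically trivial bundle to a bundle in $U$, with leg in $\bY_0$. It is open in a bundle of Schubert cells over $B\bG\times_S\bY_0$, and also in one over $U\times_S\bY_0$. Schubert cells are iterated affine bundles over flag varieties; see \cite[7.8]{LH24} and \cite[Proposition VI.2.4]{FS21}. Also, $\bY_0\to S$ is v-locally a punctured open disc. So this stack is smooth over both $S$ and $U$. As $\mu$ varies, these stacks cover $U$, by \cite[Proposition III.3.1]{FS21} applied to the fibers. This proves i).

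Let $\ga$ be the element $(m\nu)(\varpi)^{\pm1}$ of $\bG_b(\bE)$ that acts on each $\cN$ by a positive power of $\varpi$. By \eqref{eqn:decent}, it acts on $\tM_b$ as the $q^m$-Frobenius or its inverse. The convergence and divergence hypotheses of \cite[Lemma II.2.17]{FS21} concern one orbit at a time. They hold in each fiber by the proof of \cite[Proposition V.3.6]{FS21}, so they hold for $\tM_b\times_ST$. That lemma and its proof give ii), and show that $(\cX_b\times_ST)/\ga^\ZZ$ is spatial.

Now work over $\FF_{q^m}$ and take $T=S\times\Spd\FF_{q^m}(\!(t)\!)$. Absolute Frobenius acts trivially on topological spaces, so $\cX_b\times(\Spd\FF_{q^m}(\!(t)\!)/\varphi^{m\ZZ})$ is also a spatial diamond. The fibers of $\cX_b$ are diamonds \cite[Proposition V.3.6]{FS21}. Hence \cite[Lemma II.3.8]{FS21} shows that $\cX_b$ is a spatial diamond, which proves iii).
\end{proof}

\section{Gluing the strata}\label{s:gluing}
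This section constructs left adjoints to the stalk functors in the family and proves that they have compact stalks. We deduce that the category of sheaves of a given level is constant near $\infty$.

\subsection{}\label{ss:adjoint}
Put $\omega=f^!\one$. By Proposition \ref{ss:charts}.i), it is the ratio of the dualizing complexes of $\cM_b$ and $U$ over $S$. So $\omega$ is invertible, and both $\omega$ and the trace $f_!\omega\to\one$ restrict on each fiber to those of $f_i$. After any base change to $Y\to S$, define
\[s_{b\sharp}=f_!(\gr^*(-)\otimes\omega):D(B\bG_b\times_SY)\to D(U\times_SY).\]
This functor is $D(Y)$-linear and commutes with base change.
\begin{thm*}
The functor $s_{b\sharp}$ is fully faithful and left adjoint to $s_b^*$.
\end{thm*}
\begin{proof}
Let $Z$ be in $D(U\times_SY)$. We first claim that restriction to the zero section gives an isomorphism $\gr_*f^*Z\cong s_b^*Z$. By descent, it suffices to show the following for $T$ over $Y$: the extension by zero of $Z$ from $\cX_b\times_ST$ to $\tM_b\times_ST$ has zero pushforward to $T$.

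By excision, Proposition \ref{ss:strata}, and Lemma \ref{ss:BK}, the object $Z$ lies in the subcategory generated by exterior products. This remains true after pushing forward from $\cX_b\times_ST$ to $\cX_b\times T$, because the diagonal of $S$ is an intersection of finite unions of clopen rectangles. So Lemma \ref{ss:ends} applies.

The automorphism $\ga$ rescales $\rad$, and $\log\rad$ is bounded on the quasicompact set $\cW-\ga\cW$. After inverting $\rad$ if necessary, it therefore extends continuously by $0$ along the zero section, and $\{\rad\leq c\}$ is proper over $T$. By Lemma \ref{ss:ends}.ii), the $!$-pushforward of $Z$ from $\{c'<\rad\leq c\}$ vanishes. Taking the colimit as $c'\to0$ and then the limit as $c\to\infty$ proves the claim.

The claim and the trace give a natural transformation
\[\varepsilon:s_{b\sharp}s_b^*Z=f_!(\gr^*\gr_*f^*Z\otimes\omega)\to f_!(f^*Z\otimes\omega)\to Z,\]
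which is compatible with base change. On the fiber at $i$, the map $f_i$ is smooth, so $\varepsilon$ is the counit of an adjunction. Its unit is an isomorphism, since $s_b^*$ has a fully faithful right adjoint by Proposition \ref{ss:strata}. Hence $s_b^*\varepsilon$ and $\varepsilon s_{b\sharp}$ are isomorphisms on all fibers, and so they are isomorphisms.

It follows that $s_{b\sharp}s_b^*$ is a colocalization \cite[Proposition 5.2.7.4]{Lur09}. Extension by zero from $\Bun^b$ gives a section of $s_b^*$, so the isomorphism $s_b^*\varepsilon$ yields $s_b^*s_{b\sharp}\cong\id$. Thus $s_{b\sharp}$ is an equivalence onto the image of the colocalization, and
\[\Hom(s_{b\sharp}M,Z)=\Hom(s_{b\sharp}M,s_{b\sharp}s_b^*Z)=\Hom(M,s_b^*Z).\qedhere\]
\end{proof}

\subsection{}\label{ss:compact}
By Theorem \ref{ss:adjoint}, the objects $s_{b\sharp}\cInd_\KK\one$ are compact generators of $D(U)$.
\begin{prop*}
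The functors $s_b^*:D(U)\to D(B\bG_b)$ preserve compact objects.
\end{prop*}
\begin{proof}
Filter $U$ by open substacks, adding one stratum at a time in order of increasing Newton point, and use induction. Let $j:U'\to U'\cup\Bun^b$ be one step. It suffices to show that $j^*s_{b\sharp}\cInd_\KK\one$ is compact. This object corepresents $Z\mapsto R\Ga(S,(s_b^*j_*Z)^\KK)$.

By Theorem \ref{ss:adjoint}, the trace induces an isomorphism
\[s_b^*j_*Z=\gr_*f^*j_*Z\to\gr_*(f^!j_*Z\otimes\omega^{-1}).\]
Let $j'$ be the inclusion of the nonsplit locus $f^{-1}(U')$. Then $f^!j_*Z=j'_*f^!Z$, so this isomorphism factors through $\gr_*j'_*f^*Z$. Our functor is therefore a retract of $Z\mapsto R\Ga(\cX_b/\underline\KK,f^*Z)$. By averaging, it is a retract of $Z\mapsto R\Ga(\cX_b,f^*Z)$. The latter commutes with colimits by Lemma \ref{ss:ends}.i).
\end{proof}

\subsection{}\label{ss:functors}
Integral Hecke algebras can have infinite global dimension, so spreading out functors requires a boundedness condition. Here all categories are compactly generated and $O$-linear, and all functors are linear and preserve colimits.

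Call a category $\cC$ with a compact generator $A$ \emph{almost smooth} if the following holds. Let $\cF:\cC\to\cE$ preserve compact objects, and let $\cG_\alpha:\cC\to\cE$ be a filtered system such that the $\Hom(\cF A,\cG_\alpha A)$ are uniformly bounded below. Then the $\Nat(\cF,\cG_\alpha)$ are uniformly bounded below, and their colimit is $\Nat(\cF,\varinjlim\cG_\alpha)$.
\begin{lem*}\hfill
\begin{enumerate}[i)]
\item The derived category of $H=\cH(\KK)_\infty\otimes O$ is almost smooth.
\item Let $\cC$ be almost smooth, and suppose that the $\Hom$ between compact objects of $\cE$ is bounded below. Let $\cF,\cG:\cC\otimes R\to\cE\otimes R$ be $R$-linear and preserve compact objects. Then germs at $\infty$ of transformations $\cF\to\cG$ correspond bijectively to transformations $\cF_\infty\to\cG_\infty$. In particular, $\cF\cong\cF_\infty\otimes R$ near $\infty$. If $\Ga$ acts on $\cE$, the same holds $\Ga$-equivariantly.
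\end{enumerate}
\end{lem*}
\begin{proof}
For i), we have $\Nat(\cF,\cG)=\Hom_{H\otimes H^{\mathrm{op}}}(H,\Hom(\cF H,\cG H))$. The ring $H\otimes H^{\mathrm{op}}$ is a Hecke algebra of a product group, so it is noetherian \cite[Theorem 1.1]{DHKM}. Now resolve $H$ by finite free bimodules.

For ii), apply the definition to the restrictions of $\cG$ to smaller and smaller neighborhoods of $\infty$. The identity of $\cF_\infty$ then spreads to $\cF_\infty\otimes R\to\cF$. Its cone at $A$ is compact and vanishes at $\infty$, so it vanishes nearby. For the equivariant statement, apply $R\Ga(\Ga,-)$. This commutes with filtered colimits that are uniformly bounded below, since $\Ga$ is virtually cyclic.
\end{proof}

\subsection{}\label{ss:constant}
Let $\Sg$ be a level whose underlying set is the set of strata of $U$. Spread its subgroups out to $\KK_b$. Let $\cC_\Sg\subseteq D(U)$ consist of the $Z$ such that each $s_b^*Z$ lies in the subcategory generated by $\cInd_{\KK_b}\one$. Put $A_\Sg=\bigoplus_bs_{b\sharp}\cInd_{\KK_b}\one$, and call $\Sg$ \emph{closed} if $A_\Sg$ lies in $\cC_\Sg$.

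Every level is bounded by a closed one. Indeed, $s_{b\sharp}$ has stalks only at $b$ and at smaller Newton points, so Proposition \ref{ss:compact} lets us choose the $\KK_b$ in order of decreasing Newton point.

If $\Sg$ is closed, then $A_\Sg$ generates $\cC_\Sg$. To see this, take the cone of $s_{b\sharp}s_b^*Z\to Z$ for a maximal $b$ in the support of $Z$, and repeat. The same argument applies on fibers and with coefficients in $\La$. Thus
\[\cC_{\Sg,i}\otimes_O\La=D(\Bun_{\bG_i},\La)_\Sg,\]
where we extend by zero from $U$. By Theorem \ref{ss:adjoint} and Lemma \ref{ss:BK}, the objects $A_\Sg\boxtimes M$ generate a full subcategory of $D(U\times_SY)$ equivalent to $\cC_\Sg\otimes_RD(Y)$. Its inclusion has a colimit-preserving right adjoint, and these subcategories generate $D(U\times_SY)$ as $\Sg$ varies.
\begin{thm*}
Let $\Sg$ be closed. Then $\cC_{\Sg,\infty}$ is almost smooth, and the $\Hom$ between its compact objects is bounded. Near $\infty$, there is an $R$-linear equivalence $\cC_{\Sg,\infty}\otimes R\cong\cC_\Sg$ that is the identity at $\infty$ and is given on stalks by Proposition \ref{ss:Kazhdan}.
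\end{thm*}
\begin{proof}
Boundedness follows from adjunction and Proposition \ref{ss:compact}. For the rest, use induction on the filtration by open substacks. Let $j:U'\to U'\cup\Bun^b$ be one step, with corresponding categories $\cC'$ and $\cC$. Let $\cC_b$ be generated by $\cInd_{\KK_b}\one$, and put $\Psi=j^*s_{b\sharp}:\cC_b\to\cC'$. By excision, $\cC$ is the category of triples $(M,Z,\Psi M\to Z)$ with $M$ in $\cC_b$ and $Z$ in $\cC'$.

The category $\cC'$ is constant by induction, and $\cC_b$ is constant by Proposition \ref{ss:Kazhdan} and Lemma \ref{ss:BK}. The functor $\Psi$ preserves compact objects, so it is constant by Lemma \ref{ss:functors}. Hence $\cC$ is constant, compatibly with $s_b^*$ and $j^*$.

Finally, for functors out of $\cC_\infty$, the complex $\Nat(\cF,\cG)$ is the fiber of
\[\Nat(\cF s_{b\sharp},\cG s_{b\sharp})\oplus\Nat(\cF j_!,\cG j_!)\to\Nat(\cF j_!\Psi,\cG s_{b\sharp}).\]
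So almost smoothness passes from $\cC_{b,\infty}$ and $\cC'_\infty$ to $\cC_\infty$.
\end{proof}

\section{Satake sheaves in families}\label{s:Satake}
This section spreads out the Satake sheaves from $\infty$ and identifies their other fibers. The Satake equivalence over $S$ in \cite[\S8]{LH24} concerns $\ell$-adically complete sheaves, so it does not suffice for this. We only use the equivalence over each individual field.

\subsection{}\label{ss:Tate}
Let $\Hck$ and $\Gr$ be the local Hecke stack and the affine Grassmannian with one leg \cite[\S7]{LH24}, pulled back to $\bY$, where $\bG$ is split. Let $\cD\subseteq D(\Hck)$ consist of the objects supported on finitely many Schubert cells whose pullback along each standard section $[\mu]:\bY\to\Hck$ is unipotent. Define $\cD_i$ in the same way over $\bY_i$. Part i) below is the usual argument for stratified Tate sheaves; compare \cite{RS20} and \cite[\S\S VI.5--VI.6]{FS21}.
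\begin{lem*}\hfill
\begin{enumerate}[i)]
\item Objects of $\cD$ are universally locally acyclic on $\Gr$ over $\bY$. The category $\cD$ is stable under Verdier duality and convolution.
\item For $A,A'$ in $\cD$, the complex of $R$-modules $\Hom(A,A')$ is bounded below, and each of its cohomology modules is constant near $\infty$. Its fiber at $i$ is $\Hom(A_i,A'_i)$. Realization is fully faithful on each $\cD_i$.
\end{enumerate}
\end{lem*}
\begin{proof}
The sheaf $B_{\mathrm{dR}}^+$ is contractible, by multiplying with the Teichm\"uller lift of a coordinate on the unit disc. Hence so are the pro-unipotent groups below, and pullback along their torsors is fully faithful.

The pro-unipotent radical of the Iwahori subgroup acts transitively on each Iwahori orbit. So an equivariant sheaf is constant on each orbit. On $\Gr$, every object of $\cD$ therefore lies in the thick subcategory generated by the extensions by zero of $\one$ from these orbits.

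Averaging along a minimal parahoric subgroup preserves Iwahori-equivariant sheaves with unipotent stalks. Indeed, each new stalk is the cohomology of $\mathbb P^1$ with coefficients in a sheaf that is constant and unipotent on $\mathbb A^1$ and on its complement. By induction on length, the same thick subcategory is generated by the pushforwards of $\one$ from Demazure resolutions. These resolutions are iterated $\mathbb P^1$-bundles, so the pushforwards are universally locally acyclic and self-dual up to shift. Convolution with one of them is a translation followed by averaging functors. This proves i).

For ii), let $M$ be the pushforward to $\bY$ of the internal Hom from $A$ to $A'$ on $\Gr$. It is dual to the cohomology of $A\otimes\mathbb DA'$, so it is unipotent and compatible with base change. Let $M_\bG$ be the cohomology of $\bG$ over $\bY$, which is unipotent by the Bruhat decomposition. It is also the cohomology of $L^+\bG$. Descent along $\Gr\to\Hck$ expresses $\Hom(A,A')$ as the totalization of the complexes
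\[R\Ga(\bY,M\otimes M_\bG^{\otimes n}).\]
Applying Lemma \ref{ss:fields}.i) with a uniformizer of $\bF$ shows that these are perfect over $R$. Their fibers are then $\ell$-adically complete, so they compute $\ell$-adic cohomology. In particular, they are bounded below uniformly in $n$. Each cohomology module of the totalization thus depends on finitely many terms, and ii) follows.
\end{proof}

\subsection{}\label{ss:spread}
For $V$ in $\Rep_O\hG$, let $S_{V,i}$ be the Satake sheaf over $\bY_i$, normalized using $\sqrt q$ \cite[Theorem VI.11.1]{FS21}. The functor $V\mapsto S_{V,i}$ is exact, monoidal, and $\Ga$-equivariant. These sheaves extend over $\Spd\cO_{\breve F_i}$, so their cohomology sheaves are constant on each cell \cite[\S VI.6]{FS21}. They are therefore finite extensions of shifts of extensions by zero of constant sheaves. By Lemma \ref{ss:Tate}.ii), the functor lifts uniquely to $\cD_i$.

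By the same lemma, these finite extensions and the morphisms between them spread out from $\infty$. We obtain an exact, monoidal, $\Ga$-equivariant functor $V\mapsto\cS_V$ to the homotopy category of germs of objects of $\cD$, with $\cS_{V,\infty}=S_{V,\infty}$.

If $V$ is a representation of $\hG\rtimes Q$, then $\cS_V$ is a $\Ga$-equivariant object on a single neighborhood of $\infty$. Indeed, its negative self-extensions vanish near $\infty$, so an equivariant structure is just a cocycle in the homotopy category, and $\Ga$ is finitely presented.

\subsection{}\label{ss:rigid}
It remains to compare $\cS_{V,i}$ with $S_{V,i}$. The rigidity of $\Rep\hG$ used here is related to the classification of its monoidal autoequivalences in \cite{NT11}.
\begin{prop*}
Let $\cV$ and $N$ be as in Theorem A. For large $i$, there are $\Ga$-equivariant isomorphisms $\cS_{V,i}\otimes\Zl\cong S_{V,i}\otimes\Zl$ for $V$ in $\cV$ that carry $\cS_{x,i}$ to $S_{x,i}$ for all $x$ as in Theorem A.iii).
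\end{prop*}
\begin{proof}
\emph{The fibers are Satake sheaves.} Let $d_\mu$ be the dimension of the Schubert cell of $\mu$. A universally locally acyclic sheaf lies in the Satake category exactly when it and its Verdier dual have stalks in degrees $\leq-d_\mu$ at each $[\mu]$. For $\cS_V$, these stalks form perfect complexes over $R$, so they are constant near $\infty$. For large $i$, the sheaf $\cS_{V,i}$ thus corresponds to a representation $V_i$ of $\hG$, with a commuting unipotent action of the inertia group of $F_i$.

After inverting $\ell$, intersection complexes are also characterized by their stalks and those of their duals. So if $V[\frac1\ell]$ is irreducible, then $V_i[\frac1\ell]\cong V[\frac1\ell]$ and inertia acts trivially. Isogenies spread out, so this holds for every $V$.

\emph{Highest weights.} Suppose that the weights of $V$ are at most $\la$. The weight space $V_i(\la)$ is $H_c^{d_\la}$ of $\cS_{V,i}$ on the affine cell where the semi-infinite orbit of $\la$ meets $\Gr_{\leq\la}$ \cite[\S VI.11]{FS21}. The cohomology of this cell is a unipotent object on $\bY$. Its pullback to $\bY_0$ is canonically constant near $\infty$ by \ref{ss:germs}. We get germs of isomorphisms
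\[\tau_\la:V_i(\la)\cong V(\la)\]
that are functorial in $V$ and compatible with $\Ga$.

They are also compatible with tensor products. Indeed, the convolution map is an isomorphism over the cell for $\la+\la'$, identifying it with the twisted product of the cells for $\la$ and $\la'$. On highest weight spaces, the monoidal structure given by fusion is the resulting K\"unneth isomorphism, which is defined over $\bY$.

\emph{Passing to a limit.} The proposition involves only finitely many conditions. It therefore suffices to prove it for almost all $i$ with respect to an arbitrary nonprincipal ultrafilter on $\NN$. Let $O^*$ be the ultrapower of $\Zl$. It is a valuation ring with algebraically closed fraction field $L^*$.

For fixed $V$, the matrix coefficients of the $V_i$ lie in one finite $O$-submodule of $\cO(\hG)$. So the ultraproduct $\cF(V)$ of the $V_i\otimes\Zl$ is a representation of $\hG$ over $O^*$. The functor
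\[\cF:\Rep_O\hG\to\Rep_{O^*}\hG\]
is $O$-linear, exact, monoidal, and $\Ga$-equivariant. Over $L^*$, it is an equivalence that fixes the class of each irreducible representation. It suffices to identify $\cF$, monoidally and $\Ga$-equivariantly, with extension of scalars.

\emph{Symmetry.} Work over $L^*$, and transport the usual symmetry along $\cF$. The result differs from the usual symmetry by natural automorphisms $c_{V,V'}$ of $V\otimes V'$. The hexagon axiom gives $c_{V\otimes V,V'}=c_{13}c_{23}$. Naturality for the swap of $V\otimes V$ then gives $c_{13}c_{23}=c_{23}c_{13}$.

Hence the coefficients of $c_{V,V'}$ in $\End V'$ generate a commutative $\hG$-stable algebra. Since $\hG$ is connected, it preserves each common eigenspace. If $V'$ is irreducible, the coefficients are therefore scalars. If $V$ is also irreducible, then $c_{V,V'}$ is a scalar by Schur's lemma. The $\tau_\la$ show that it is $1$ on the highest weight line. So $\cF$ is symmetric.

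\emph{Conclusion.} Every $\hG$-torsor over $O^*$ is trivial. By Tannaka duality, $\cF$ is thus restriction along an endomorphism of $\hG_{O^*}$. Over $L^*$, this endomorphism fixes all irreducible representations, so it is conjugation by an element of $\hG_{\mathrm{ad}}(L^*)$. That element maps the integral Lie algebra into itself with determinant $1$, so it lies in $\hG_{\mathrm{ad}}(O^*)$. It then lifts to $\hG(O^*)$. We obtain a monoidal isomorphism $\iota$ from $\cF$ to extension of scalars.

For $\ga$ in $\Ga$, we have $\ga(\iota)=z_\ga\iota$ with $z_\ga$ central. On highest weight spaces, $\iota=\la(y)\tau_\la$ for a single element $y$ of the maximal torus $\hT(O^*)$. Equivariance of $\tau$ gives $\ga(y)=z_\ga y$, so the image of $y$ in $\hT_{\mathrm{ad}}$ is $\Ga$-fixed.

Since $\Ga$ permutes the simple roots, $\hT_{\mathrm{ad}}^\Ga$ is a torus. Its $O^*$-points are divisible, so they are norms for $Q$, and they lift to $\hT^\Ga(O^*)$. After multiplying $\iota$ by a central element, we can therefore assume that $y$ is $\Ga$-fixed. Then all $z_\ga$ equal $1$.
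\end{proof}

\section{Hecke operators over close fields}\label{s:final}
This section bounds the level and the ramification of Hecke operators in the family, and then proves the three theorems.

\subsection{}\label{ss:Hecke}
Let $Y$ be a v-stack over $\bY$, and let $p_1,p_2$ be the projections from the global Hecke stack \cite[9.2]{LH24} to $\Bun\times_SY$. For $A$ in $\cD$, put $T_A=p_{2!}(p_1^*(-)\otimes A)$. These functors are $D(Y)$-linear, commute with base change, and turn convolution into composition.

Both projections are proper on the support of $A$, and $A$ is universally locally acyclic for both by Lemma \ref{ss:Tate}.i). So the right adjoint of $T_A$ is $p_{1!}(\mathbb DA\otimes p_2^*(-))$, which preserves colimits. Hence $T_A$ preserves compact objects.
\begin{prop*}
Let $\Sg$ be a closed level. There exist a closed level $\Sg^+\geq\Sg$ and a finite extension $\bF'$ of $\bF$, Galois over $\bE$, such that the following holds near $\infty$.
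\begin{enumerate}[i)]
\item The functor $T_A$ sends $\cC_\Sg$ to $\cC_{\Sg^+}\otimes_RD(\bY)$.
\item Wild inertia of $F'_i$ acts trivially on the functor $\cC_{\Sg,i}\to\cC_{\Sg^+,i}$ obtained by applying $r$ to the fiber at $i$.
\end{enumerate}
\end{prop*}
\begin{proof}
The unit of $D(\bY)$ is compact by Lemma \ref{ss:ends}.i), so $Z=T_A(A_\Sg\boxtimes\one)$ is compact. It is the colimit of its extensions by zero from the open substacks $U$, so it is supported on one of them. There it is the colimit of its projections to the subcategories $\cC_{\Sg^+}\otimes_RD(\bY)$, so it lies in one of them. This proves i).

By Lemma \ref{ss:fields}.iii), after a finite extension $F'_\infty$, the object $Z_\infty$ is a retract of a finite complex built from $A_{\Sg^+,\infty}\boxtimes\one$. Spread $F'_\infty$ out to $\bF'$. By \ref{ss:germs}, the complex and the retraction spread out over $\Spd\breve\bF'$. Over this base, $T_A(\cC_\Sg)$ thus lies in the subcategory generated by $A_{\Sg^+}\boxtimes\one$. Now ii) follows from Lemma \ref{ss:fields}.ii).
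\end{proof}

Over a single field $E_i$, the Hecke operator $T_V$ of the introduction is obtained by applying $r$ to $T_{S_{V,i}}$. The $\Ga$-equivariant structure descends $T_{S_{V,i}}$ to $\Div^1_i$, which gives the action of $W_i$. By \ref{ss:sheaves}.c), these constructions reduce modulo $\ell^n$ to those of \cite[\S IX.2]{FS21}.

\subsection{}
We can now compare the fibers.
\begin{proof}[Proof of Theorem A]
We can assume that $\Sg_0$ is closed. Apply Proposition \ref{ss:Hecke} repeatedly to the $\cS_V$ for $V$ in $\cV$. This gives closed levels $\Sg_1,\dotsc,\Sg_N$ and one extension $\bF'$. Let $P'$ be the wild inertia subgroup of $F'_\infty$, and take $d>0$ with $I'^d\subseteq P'$. By \ref{ss:setup}.a), its counterpart $P$ is the wild inertia subgroup of $F'_i$ for large $i$.

Theorem \ref{ss:constant} identifies $\cC_{\Sg_N}$ with $\cC_{\Sg_N,\infty}\otimes R$. This respects the smaller levels, because Proposition \ref{ss:Kazhdan} matches their idempotents near $\infty$. Let $\Phi$ be the fiber at $i$ of this equivalence, tensored with $\La$. This proves i).

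Now pull the leg back to $\bY_0$, and put $\cE=\cC_{\Sg_N,\infty}\otimes_OD(\Spd\breve F_\infty)$. By Theorem \ref{ss:constant} and Lemma \ref{ss:fields}.iii), the $\Hom$ between compact objects of $\cE$ is bounded. For $V$ in $\cV$, we have a $\Ga$-equivariant functor
\[T_{\cS_V}:\cC_{\Sg_{N-1},\infty}\otimes R\to\cE\otimes R\]
that preserves compact objects. Near $\infty$, Lemma \ref{ss:functors}.ii) gives a $\Ga$-equivariant isomorphism
\[\Theta_V:T_{\cS_V,\infty}\otimes R\xrightarrow{\sim}T_{\cS_V}\]
that is the identity at $\infty$.

For $x$ as in iii), consider the square formed by the $\Theta_V$ and by $\cS_x$. It commutes at $\infty$, so it commutes nearby by the same lemma. The possible $x$ form finitely many finite $O$-modules, so one neighborhood works for all of them.

Take the fiber at a large $i$, extend scalars to $\La$, and use Proposition \ref{ss:rigid} to replace $\cS_{V,i}$ and $\cS_{x,i}$ by $S_{V,i}$ and $S_{x,i}$. Applying $r$ gives isomorphisms $\theta_V$ that satisfy iii).

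Since $\Theta_V$ descends to $S\times\Div^1_\infty$, the isomorphism $\theta_V$ commutes with $W_\infty$, acting on $T_V$ through $W_\infty\to W_i$. The groups $P'$ and $P$ act trivially by Proposition \ref{ss:Hecke}.ii). So \ref{ss:legs} gives ii). Finally, enlarge $d$ to exceed $e_i$ for the finitely many $i$ that we discarded.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Theorem A with $\Sg_0=\{(1,K')\}$, $\cV=\{V_1,\dotsc,V_m\}$, and $N=m$. Put $\Sg=\Sg_N$. The functor $s_b^*T_{V_1}\dotsm T_{V_m}$ between derived categories of Hecke algebras is $\La$-linear and preserves colimits. The bimodule that represents it is the complex in question. The $\theta_{V_j}$ identify this functor with its counterpart over $E'$, compatibly with the Weil group action on each factor.
\end{proof}

\subsection{}\label{ss:excursion}
To pass to $L$-parameters, we use the standard description of excursion operators. Let $\mathrm{Par}$ be the stack $Z^1(W/P,\hG)/\hG$ over $\Ql$. A representation $V$ of $\hG\rtimes Q$ gives a vector bundle on $\mathrm{Par}$ with an action of $W$.
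\begin{lem*}
Every endomorphism of this vector bundle has the form
\[V\xrightarrow{x}V_1\otimes\dotsb\otimes V_n\xrightarrow{\ga_1\otimes\dotsb\otimes\ga_n}V_1\otimes\dotsb\otimes V_n\xrightarrow{\xi}V,\]
where $x$ and $\xi$ are $\hG$-equivariant and the $\ga_j$ lie in $W/P$.
\end{lem*}
\begin{proof}
Evaluation at finitely many elements of $W/P$ embeds $Z^1(W/P,\hG)$ as a closed subscheme of some $(\hG\rtimes Q)^m$ \cite[\S VIII.1]{FS21}. By reductivity, the endomorphism lifts to an equivariant map $(\hG\rtimes Q)^m\to\End V$. For a large enough representation $V'$, this map is the restriction of an equivariant linear map $(V'\otimes V'^\vee)^{\otimes m}\to\End V$. Let $\xi$ be given by this linear map, let $x$ be coevaluation, and let the $m$ chosen elements act on the factors $V'$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $\Sg_0=\{(b,K')\}$. The parameters for $G_b$ can be computed on the open stratum $\Bun^b_G$ \cite[Theorem IX.7.2]{FS21}. Our operators $T_\xi\circ\ga_\bullet\circ T_x$ on $\cInd_K^{G_b(E)}O$ are elements of a Hecke algebra, which is a free $O$-module. They agree with the excursion operators of \cite{FS21} modulo every power of $\ell$, so they equal them.

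First take $\Ql$-coefficients, and apply Theorem A to a faithful $V$. For $\ga$ in $P$, the excursion operator that computes $\mathrm{tr}(\rho(\ga)\mid V)$ equals $\dim V$. Since $\rho(\ga)$ has finite order, it is trivial. The same holds for $\rho'$. So both parameters are points of the same stack $\mathrm{Par}$, which does not depend on $E$, $\pi$, or $\pi'$.

The ring of functions on $\mathrm{Par}$ is finitely generated and separates semisimple parameters. Write its generators as in Lemma \ref{ss:excursion} with $V=\one$, and apply Theorem A again to all the representations that occur. Parts ii) and iii) of that theorem show that each generator acts on $\pi$ and $\pi'$ by the same scalar. This proves i) over $\Ql$.

Every excursion operator lies in an integral Hecke algebra, so it is determined by its action on irreducible representations over $\Ql$. Hence all excursion operators depend only on Weil group elements modulo $I^d$, and they correspond under \eqref{eqn:Kaz}. Reducing modulo $\ell$ proves i) over $\Fl$.

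For ii), the representation $\pi'$ is supercuspidal, by compatibility with parabolic induction \cite[Corollary IX.7.3]{FS21}. Since $G'$ is semisimple, there are finitely many such $\pi'$, and each has level $\Sg_0$. The point $\rho$ is a connected component $*/S_\rho$ of $\mathrm{Par}$. By definition, $\Act_\chi$ is the spectral action of the vector bundle $\chi$ on this component; see \cite[\S X.2]{FS21} and \cite{Sch25}.

Choose $V$ whose restriction to $S_\rho$ contains $\chi$. Then $\chi$ is the image of an idempotent endomorphism of the bundle $V$. By Lemma \ref{ss:excursion}, $\Act_\chi(\pi)$ is the image of an idempotent $T_\xi\circ\ga_\bullet\circ T_x$ on $T_V(\pi)$, and likewise over $E'$. Apply Theorem A to the finitely many representations that arise in this way. It gives $\Phi(\Act_\chi(\pi'))\cong\Act_\chi(\pi)$ for all $\pi'$ and $\chi$ at once. The last statement follows from the Weil-equivariant decomposition
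\[T_V(\pi)=\bigoplus_\chi\Act_\chi(\pi)\otimes\Hom_{S_\rho}(\chi,V),\]
which holds for every $V$ \cite[\S X.2]{FS21}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BI26} S.~Bartling and K.~Ito. Close fields, affine Springer fibers and fundamental lemmas. arXiv:2603.18574.

\bibitem{Ber84} J.~N. Bernstein. Le ``centre'' de Bernstein. In \emph{Representations of reductive groups over a local field}, pages 1--32. Hermann, 1984.

\bibitem{CGP} B.~Conrad, O.~Gabber, and G.~Prasad. \emph{Pseudo-reductive groups}. Cambridge University Press, second edition, 2015.

\bibitem{DHKM} J.-F. Dat, D.~Helm, R.~Kurinczuk, and G.~Moss. Finiteness for Hecke algebras of $p$-adic groups. arXiv:2203.04929.

\bibitem{Del84} P.~Deligne. Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$. In \emph{Representations of reductive groups over a local field}, pages 119--157. Hermann, 1984.

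\bibitem{FS21} L.~Fargues and P.~Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem{GHS} W.~T. Gan, M.~Harris, and W.~Sawin, with an appendix by R.~Beuzart-Plessis. Local parameters of supercuspidal representations. arXiv:2109.07737.

\bibitem{Gan22} R.~Ganapathy. A Hecke algebra isomorphism over close local fields. arXiv:2103.12363.

\bibitem{Gan26} R.~Ganapathy. A variant of the Kazhdan isomorphism over close local fields. arXiv:2612.50368.

\bibitem{HM24} C.~Heyer and L.~Mann. 6-functor formalisms and smooth representations. arXiv:2410.13038.

\bibitem{Kaz86} D.~Kazhdan. Representations of groups over close local fields. \emph{J. Analyse Math.}, 47:175--179, 1986.

\bibitem{Kot85} R.~E. Kottwitz. Isocrystals with additional structure. \emph{Compositio Math.}, 56:201--220, 1985.

\bibitem{Kot14} R.~E. Kottwitz. $B(G)$ for all local and global fields. arXiv:1401.5728.

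\bibitem{LH24} S.~D. Li-Huerta. On close fields and the local Langlands correspondence. arXiv:2407.07063.

\bibitem{LH26} S.~D. Li-Huerta. Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale. arXiv:2602.04978.

\bibitem{Lur09} J.~Lurie. \emph{Higher topos theory}. Princeton University Press, 2009.

\bibitem{NT11} S.~Neshveyev and L.~Tuset. On second cohomology of duals of compact groups. \emph{Internat. J. Math.}, 22:1231--1260, 2011.

\bibitem{RS20} T.~Richarz and J.~Scholbach. The intersection motive of the moduli stack of shtukas. \emph{Forum Math. Sigma}, 8:e8, 2020.

\bibitem{Sch24} P.~Scholze. Berkovich motives. arXiv:2412.03382.

\bibitem{Sch25} P.~Scholze. Geometrization of the local Langlands correspondence, motivically. arXiv:2501.07944.

\bibitem{TV07} B.~To\"en and M.~Vaqui\'e. Moduli of objects in dg-categories. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 40:387--444, 2007.

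\end{thebibliography}
\end{document}
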